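\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathsf E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{Multiplicity of generic maps of closed $n$-manifolds into $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the least $m$ such that every closed $n$-manifold has a generic smooth map into $\R^n$ with at most $m$ points in each fibre grows like $\exp(\Theta(\sqrt n))$. For an individual manifold we bound the corresponding number from both sides in terms of the least possible corank of its maps.
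\end{abstract}

\section{Introduction}

\begin{definition}
Let $M^n$ be a closed smooth manifold, $n\ge2$. The \emph{multiplicity} of a map $f:M\to\R^n$ is the supremum of the cardinalities of its fibres.
\end{definition}

\begin{definition}
The \emph{generic multiplicity} $\mu(M)$ is the least $m$ for which the maps of multiplicity at most $m$ form a set with nonempty interior in $\mathcal C^\infty(M,\R^n)$. We write $\mu(n)$ for the supremum of $\mu(M)$ over all closed $n$-manifolds.
\end{definition}

Topologically stable maps form an open dense set by Mather's theorem (see \cite{GWPL}), so $\mu(M)$ is also the least multiplicity of a topologically stable map $M\to\R^n$.

\begin{definition}
The \emph{corank} of a smooth map $f:M\to\R^n$ at $x$ is $\dim\ker df_x$. We write $\kappa(M)$ for the least $r$ such that some smooth map $M\to\R^n$ has corank at most $r$ everywhere.
\end{definition}

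Compactness gives $\kappa(M)\ge1$ and transversality gives $\kappa(M)\le\sqrt n$.

The problem of how small the fibres of a generic map can be made goes back to Gromov \cite{Gromov}. For maps into $\R^{n+1}$ transversality bounds the multiplicity by $n+1$, but in equal dimensions it gives no bound. Gromov \cite[p.~447]{Gromov} showed that every closed $n$-manifold has a smooth map into $\R^n$ of multiplicity at most $4n$ (see also \cite{BK}). The lower bounds known to us are all at most linear in $n$. Characteristic classes can force Morin singularities, which give up to $n+1$ points in a fibre, see \cite[Section 2]{Karasev}. Karasev \cite{Karasev} and Blagojevi\'c and Karasev \cite{BK} found obstructions that apply to all continuous maps; for example, if $n=2^l-2$, then every map $\R P^n\to\R^n$ has multiplicity at least $2^{l-1}$.

In complex geometry, points of high corank are known to produce fibres of exponentially large length \cite[Section 7.2]{Lazarsfeld}, and the algebraic multiplicities that occur in generic families were estimated from above in \cite{GK} and \cite{Pukhlikov}. These results do not bound $\mu(M)$ from either side: algebraic multiplicity counts non-real solutions too, and it concerns one point rather than a whole fibre.

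We prove that $\log\mu(n)$ has order $\sqrt n$. In particular generic maps do not attain the bound $4n$, nor any polynomial bound. The lower estimate comes from a result on real solutions of quadratic systems, which also produces large affine sections of arbitrary immersed manifolds. The upper estimate comes from a direct construction.

\section{Estimates for $\mu(M)$, the generic multiplicity of a closed manifold}

{\bf Notation:} A point is \emph{regular} for a map between manifolds of equal dimension if the differential is invertible there. We abbreviate $\kappa(M)$ to $\kappa$.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that for every closed $M^n$ the maps that have at least $e^{c\kappa}$ regular points in one fibre form an open dense subset of $\mathcal C^\infty(M,\R^n)$. Hence $\mu(M)\ge e^{c\kappa}$. When $\kappa$ is sufficiently large, one can take $c=1/195$.
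\end{theorem}

\begin{theorem}\label{thm:upper}
For every closed $M^n$ we have
\begin{enumerate}[a)]
\item $\displaystyle\mu(M)\le(2n)^{15}\prod_{j=1}^{\kappa}\Bigl(1+\frac n{j^2}\Bigr)^6$;
\item $\mu(M)\le(2n)^{15}\min\bigl\{(n+1)^{6\kappa},\,e^{6\pi\sqrt n}\bigr\}$.
\end{enumerate}
\end{theorem}

Both theorems are proved in Section \ref{section:proofs}. Together they determine $\log\mu(M)$ for every $M$ up to a factor $O(\log n)$.

To estimate $\mu(n)$ we need manifolds with large $\kappa$. By the Thom--Porteous formula \cite{Porteous}, applied to the transpose of $df$, the inequality $\kappa(M)<r$ implies
$$
\det\bigl(w_{r+i-j}(M)\bigr)_{i,j=1}^r=0.
$$
Let $n\ge9$ and $r=\lfloor\sqrt n\rfloor-2$. Choose $s$ with $2r\le2^s<4r$, and then $a\equiv r-1 \pmod{2^s}$ with $r^2\le a<r^2+4r<n$. For $M=\R P^a\times S^{n-a}$ we have
$$
w(M)=(1+x)^{a+1}\equiv(1+x)^r \pmod{x^{2r}}.
$$
The matrix above is therefore triangular, with determinant $x^{r^2}\ne0$. Thus $\kappa(M)>\sqrt n-3$, and since $6\pi<19$ we get:

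\begin{cor}
For all sufficiently large $n$,
$$
e^{\sqrt n/200}\le\mu(n)\le e^{19\sqrt n}.
$$
\end{cor}

\begin{remark}
The same two bounds hold for $\mu(\C P^k)$ when $n=2k$ is large. Indeed, by \cite{Ronga} the inequality $\kappa(M)<2r$ forces $\det(p_{r+i-j}(M))_{i,j=1}^r$ to vanish rationally. For $\C P^k$ this class is $x^{2r^2}$ times the dimension of the representation of $GL_{k+1}$ with the $r\times r$ square as Young diagram. It is nonzero if $2r^2\le k$, so $\kappa(\C P^k)>\sqrt n-2$. We do not know whether $\log\mu(n)/\sqrt n$ converges.
\end{remark}

\subsection{Real solutions of quadratic systems}

Call a homogeneous quadratic map $Q:\R^r\to\R^r$ \emph{nondegenerate} if it has no zero in $\C^r\setminus\{0\}$, that is, if its resultant is nonzero. Let $\rho(r)$ be the largest integer such that for every nondegenerate $Q$ there is an affine map $\ell$ for which $Q+\ell$ has at least $\rho(r)$ regular real zeros.

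\begin{prop}\label{prop:quadrics}
We have $\rho(r)\ge2$ for all $r\ge1$, and $\rho(r)\ge e^{r/195}$ for all sufficiently large $r$.
\end{prop}

For suitable \emph{random} quadrics each equation multiplies the expected number of real solutions by $\sqrt2$, see \cite{EK}, \cite{SS}. We use the norm minimization of Kempf and Ness \cite{KN} to bring an \emph{arbitrary} nondegenerate system into a position where the integral-geometric argument of \cite{EK} retains part of this gain for a fixed fraction of the equations.

\begin{proof}
Say that $Q$ is \emph{$N$-rich} if some $Q+\ell$ has at least $N$ regular zeros. This condition is open and is invariant under linear changes of coordinates in the source and in the target.

{\it Step 1: subsystems.} Suppose that $\Pi:\R^r\to\R^m$ is a linear surjection, $b\in\R^m$, and the restriction of $\Pi Q-b$ to an $m$-dimensional affine subspace has $N$ regular zeros. Then $Q$ is $N$-rich. Indeed, let the subspace be the zero set of an affine surjection $\lambda:\R^r\to\R^{r-m}$, and complete $\Pi$ to an isomorphism $(\Pi,\Pi')$. For small $\eps>0$ the map $(\Pi Q-b,\ \lambda+\eps\Pi'Q)$ still has $N$ regular zeros, and so does $(\Pi,\Pi')Q+(-b,\lambda/\eps)$.

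Taking a line $\R v$ and a functional $\Pi$ with $\Pi Q(v)=b=1$, we get $\rho(r)\ge2$. From now on $r$ is large and $m=\lfloor r/28\rfloor$.

{\it Step 2: normalization.} Write $Q(x)=(x^TA_ix)_{i=1}^r$ with symmetric $A_i$. The resultant is constant on the $SL_r(\R)\times SL_r(\R)$-orbit of $Q$, so the closure of the orbit misses $0$. By openness and invariance of richness we may replace $Q$ by a point of this closure that minimizes $\sum\tr A_i^2$. The first variation in the two factors of the group gives
$$
\tr\Bigl(X\sum A_i^2\Bigr)=0\qquad\text{and}\qquad\sum X_{ij}\tr(A_iA_j)=0
$$
for all symmetric traceless $X$. So the matrices $\sum A_i^2$ and $(\tr A_iA_j)$ are scalar, and they have the same trace. After rescaling $Q$,
\begin{equation}\label{eq:balanced}
\sum_iA_i^2=I,\qquad\tr(A_iA_j)=\delta_{ij}.
\end{equation}
A rotation of the target preserves \eqref{eq:balanced} and makes $\tr A_i=0$ for $i<r$.

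Let $q(x)\in\R^{r-1}\subset\R^r$ consist of the first $r-1$ coordinates of $Q(x)$. Let $B_x$ be the matrix with rows $x^TA_i$, so that $Q(x)=B_xx$ and $dQ_x=2B_x$, and put
$$
\beta(x)=\tr\bigl((B_xB_x^T)^2\bigr)=\sum_{i,j}(x^TA_iA_jx)^2.
$$
If $x$ is uniformly distributed on the unit sphere, then for every matrix $X$
$$
\E(x^TXx)^2=\frac{(\tr X)^2+\tr(X^2)+\tr(XX^T)}{r(r+2)}\le\frac{(\tr X)^2+2\tr(XX^T)}{r^2}.
$$
Applying this to $X=A_i$ and to $X=A_iA_j$, and using \eqref{eq:balanced}, we obtain on the unit sphere
\begin{equation}\label{eq:moments}
\E|q|^2\le\frac2r,\qquad\E\beta\le\frac3r,\qquad\tr(B_xB_x^T)=1.
\end{equation}

{\it Step 3: the mean Jacobian.} Consider $\varphi=q/|q|:S^{r-1}\to S^{r-2}$, which is defined almost everywhere. We have $d\varphi_x=2P_xB_x/|q(x)|$, where $P_x$ is the orthogonal projection whose kernel is spanned by $q(x)$ and the last basis vector. Note that $P_xB_xx=0$.

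Fix $x$, and let $v_1,\dots,v_m$ be independent standard Gaussian vectors in $x^\perp$. Their span $V$ is uniformly distributed and is independent of $|v_1\wedge\dots\wedge v_m|$, whose mean is at most $r^{m/2}$. Hence the $m$-dimensional Jacobian of $d\varphi_x|_V$ satisfies
$$
\E_V\Jac(d\varphi_x|_V)\ge\Bigl(\frac4{r|q(x)|^2}\Bigr)^{m/2}\,\E\,|P_xB_xv_1\wedge\dots\wedge P_xB_xv_m|.
$$
The last norm is the product of the distances of each factor from the span of the preceding ones. Given $v_1,\dots,v_{i-1}$, the $i$th distance is $|PB_xv_i|$, where $P$ is an orthogonal projection with $PB_xx=0$ and $\dim\ker P\le m+1$. By the Cauchy--Schwarz inequality its second moment is
$$
1-\tr\bigl((I-P)B_xB_x^T\bigr)\ge1-\sqrt{(m+1)\beta(x)}.
$$
By the Gaussian Poincar\'e inequality its variance is at most $\|B_x\|^2\le\sqrt{\beta(x)}$. So its mean is at least $\sqrt{w(x)}$, where
$$
w=\max\Bigl\{0,\ 1-\bigl(\sqrt{m+1}+1\bigr)\sqrt\beta\Bigr\}.
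$$
Successive conditioning gives $\E_V\Jac(d\varphi_x|_V)\ge(w/a)^{m/2}$ with $a=r|q|^2/4$.

By \eqref{eq:moments} we have $\E a\le1/2$. Since $\sqrt{3/28}<1/3$, we also have $\E w\ge2/3$ for large $r$. Using $w\le1$ and H\"older's inequality,
\begin{equation}\label{eq:jacobian}
\E_{x,V}\Jac(d\varphi_x|_V)\ge\E\frac{w^{m/2+1}}{a^{m/2}}\ge\frac{(\E w)^{m/2+1}}{(\E a)^{m/2}}\ge\frac23\Bigl(\frac43\Bigr)^{m/2}.
\end{equation}

{\it Step 4: counting zeros.} Choose independently and uniformly an $(m+1)$-dimensional subspace $U\subset\R^r$ and an orthogonal projection $\Pi:\R^{r-1}\to\R^m$. By the spherical Crofton formula (see \cite{Howard}), for a fixed $U$ the expected number of points of the unit sphere $S(U)$ that $\varphi$ maps into $\ker\Pi$ is twice the mean Jacobian of $\varphi|_{S(U)}$. If $x$ is uniform in $S(U)$, then $(x,U\cap x^\perp)$ is distributed as $(x,V)$ above. So the expected number of antipodal pairs of such points is the left-hand side of \eqref{eq:jacobian}.

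By Sard's theorem these points are almost surely regular zeros of $\Pi q|_{S(U)}$. Fix $U$ and $\Pi$ for which there are at least $\frac23(\frac43)^{m/2}$ pairs of regular zeros. Apply Step 1, with $b=0$, to an affine hyperplane of $U$ that misses $0$ and meets all the corresponding lines. As $\frac1{56}\log\frac43>\frac1{195}$, the proposition follows.
\end{proof}

We fix $c>0$ such that $\rho(r)\ge e^{cr}$ for all $r\ge1$.

\begin{lemma}\label{lemma:scaling}
Let $(F,G)$ be a germ $(\R^r\times\R^{n-r},0)\to(\R^r\times\R^{n-r},0)$ in the variables $(x,u)$, with linear part $(0,u)$. Suppose that the quadratic part $Q$ of $F(x,0)$ is nondegenerate. Then there are a matrix $A$ and a vector $b$ such that for small $t>0$ the map $(F+tAx+t^2b,\ G)$ has $\rho(r)$ regular zeros that tend to $0$ with $t$.
\end{lemma}

\begin{proof}
Choose $A$ and $b$ so that $Q(x)+Ax+b$ has $\rho(r)$ regular zeros. Substitute $(tx,tu)$ for $(x,u)$ and divide the two components by $t^2$ and $t$. As $t\to0$, the resulting map converges in $\mathcal C^1$ on compact sets to $(F_2(x,u)+Ax+b,\ u)$, where $F_2$ is the quadratic part of $F$. The limit has $\rho(r)$ regular zeros, and these persist.
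\end{proof}

\subsection{Projections of immersions}

If we may vary a linear projection of a given immersion, then no genericity assumption is needed.

\begin{theorem}\label{thm:immersion}
For every immersion $\iota:M^n\looparrowright\R^N$ of a closed manifold there is an affine subspace of codimension $n$ that is transverse to $\iota$ and whose preimage has at least $e^{c\kappa/2}$ points.
\end{theorem}

\begin{proof}
The map $\Hom(\R^N,\R^n)\times M\to\Hom(TM,\R^n)$, $(\pi,x)\mapsto\pi\circ d\iota_x$, is a submersion. Hence for some $\pi$ the differential of $\pi\circ\iota$ is transverse to the corank strata. Take a point $x_0$ of corank $r\ge\kappa$, and let $T$, $K$ and $C$ be the tangent space, the kernel and the cokernel there. The composition $F:M\to\R^n\to C$ has zero differential at $x_0$; let $H:T\times T\to C$ be its Hessian. Transversality says that $H$ maps $T$ onto $\Hom(K,C)$. Therefore the form $\lambda H$ has rank at least $r$ for every nonzero complex functional $\lambda$ on $C\otimes\C$.

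Let $h\le r$ be the codimension of the cone $Z=\{z\in T\otimes\C:H(z,z)=0\}$. We claim that $h\ge r/2$. Assume $h<r$ and consider the variety of pairs $(z,[\lambda])$ with $\lambda H(z,\cdot)=0$. Projecting to $[\lambda]$ shows that its dimension is at most $(n-r)+(r-1)$. At a smooth point $z$ of a top-dimensional component of $Z$, the map $H(z,\cdot)$ vanishes on $T_zZ$ and so has rank at most $h$. Hence the dimension of the variety is at least $(n-h)+(r-h-1)$, and the claim follows.

A general $h$-dimensional subspace $K'$ of $T\otimes\C$ meets $Z$ only in $0$. Its image under $z\mapsto H(z,z)$ is a closed cone of dimension $h$, which meets the kernel of a general surjection $\Pi:C\otimes\C\to\C^h$ only in $0$. These are nonempty Zariski open conditions, so we can choose $K'$ and $\Pi$ real. Take affine functions on $\R^N$ that pull back to local coordinates $(x,u)$ centred at $x_0$, with $\ker du=K'$ at $x_0$. Lemma \ref{lemma:scaling} applies to $(\Pi F-\Pi F(x_0),\,u)$, and the map it produces has the form $\Phi\circ\iota$ with $\Phi:\R^N\to\R^n$ affine. This map has $\rho(h)\ge e^{c\kappa/2}$ regular zeros. For a regular value $y$ of $\Phi\circ\iota$ close to $0$, the subspace $\Phi^{-1}(y)$ is as required.
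\end{proof}

\section{Proofs of Theorem \ref{thm:lower} and Theorem \ref{thm:upper}}\label{section:proofs}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Openness follows from the inverse function theorem. To prove density, take any $f$ and a point where its corank is $r\ge\kappa$. In a suitable chart at this point, and in suitable affine coordinates on $\R^n$, the map $f$ has the form $(F,G)$ with linear part $(0,u)$. Add to $F$ an arbitrarily small quadratic map in $x$ that makes the quadratic part of $F(x,0)$ nondegenerate. Then add the small affine map of Lemma \ref{lemma:scaling}. Both are multiplied by a fixed cutoff function equal to $1$ near the point. The result is arbitrarily close to $f$ and has $\rho(r)$ regular points in one fibre. Proposition \ref{prop:quadrics} gives the stated bounds.
\end{proof}

For the upper bound we use the \emph{algebraic multiplicity} $\delta_x(f)$. It is the codimension, in the ring of formal power series at $x$, of the ideal generated by the components of $f-f(x)$. Put
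$$
L=\prod_{j=1}^\kappa\bigl(1+\lfloor n/j^2\rfloor\bigr),\qquad L'=n(n+1)L,\qquad\Lambda=L+L'\le2n^2L.
$$
The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lemma:semicont}
If $f_j\to f$ in $\mathcal C^\infty$ near $x$ and $f_j$ is constant on a set of $d$ points that tend to $x$, then $d\le\delta_x(f)$.
\end{lemma}

\begin{lemma}\label{lemma:generic}
There is a smooth map $f_0=(g,h_0):M\to\R^{n-1}\times\R$ such that
\begin{enumerate}[a)]
\item $\delta_x(f_0)\le L$ for all $x$;
\item $\delta_x(g,J)\le L'$ at every critical point $x$ of $f_0$, where $J$ is the Jacobian determinant of $f_0$ in a chart;
\item every fibre of $g$ contains fewer than $n$ critical points of $g$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Part $b)$ follows from $a)$, since each factor $1+n/j^2$ is at most $n+1$ and $\prod_{j\ge1}(1+n/j^2)=\sinh(\pi\sqrt n)/(\pi\sqrt n)$.

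To prove $a)$ we keep the map $g$ of Lemma \ref{lemma:generic} and replace $h_0$, first by a continuous function $u$ and then by a smooth function $h$. Write $F_y=g^{-1}(y)$, and let $\Sigma$ be the critical set of $f_0$.

By Lemma \ref{lemma:semicont}, every point $p$ is the centre of an arbitrarily small closed ball $D$ such that $f_0|_D$ has multiplicity at most $L$, every set $D\cap\Sigma\cap F_y$ has at most $L'$ points, and $f_0(p)\notin f_0(\partial D)$. A \emph{box} is a set
$$
U=D\cap f_0^{-1}(B\times I),
$$
where $D$ is such a ball, $B\subset\R^{n-1}$ is an open ball, $I$ is an open interval, and $\overline B\times\overline I$ misses $f_0(\partial D)$. Boxes are open and cover $M$. A box is also closed in $f_0^{-1}(B\times I)$, so $f_0:U\to B\times I$ is proper. If a component of $F_y\cap U$ misses $\Sigma$, then $h_0$ is a proper local diffeomorphism from it to $I$ and hence is onto. There are at most $L$ such components, and therefore
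\begin{equation}\label{eq:components}
F_y\cap U\text{ has at most }\Lambda\text{ components.}
\end{equation}
In particular $F_y$ has finitely many components. The set $F_y\cap\Sigma$ is finite too.

We shall twice use a finite smooth partition of unity on $g(M)\subset\R^{n-1}$ with each support contained in a member of a given open cover. By the covering dimension of $\R^{n-1}$ we can choose it so that at any point $y$ at most $n$ of its functions are nonzero. We call their indices \emph{active} at $y$. Put $m=6n^5\Lambda L\le12n^7L^2$.

\begin{claim}\label{claim:continuous}
There is a continuous function $u:M\to\R$ such that for every $y$ each level set of $u|_{F_y}$ is covered by $m$ boxes, and all but finitely many of these level sets have at most $m$ points.
\end{claim}

We first work near one fibre $F_{y_0}$. In each of its components $C$ mark at least one and at most $n$ points, including all the critical points of $g$ in $C$. Around the marked points take boxes $U_p=D_p\cap f_0^{-1}(B\times I_p)$ with small disjoint balls $D_p$ and a common ball $B\ni y_0$. Choose the endpoints of $I_p$ outside $h_0(F_{y_0}\cap\Sigma)$. If $B$ is small enough, then $g^{-1}(B)$ is a disjoint union of open sets $W_C\supset C$, each containing the boxes of its marked points. We call the sets $W_C$ \emph{pieces}. Moreover,
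$$
X=g^{-1}(B)\setminus\bigcup U_p
$$
is a manifold whose boundary $\bigcup D_p\cap f_0^{-1}(B\times\partial I_p)$ misses $\Sigma$, and $g$ is a proper submersion to $B$ both on $X$ and on $\partial X$.

By Ehresmann's theorem $X\to B$ is a bundle of compact $1$-manifolds. Its fibre consists of arcs only, because a circle would be a component of $F_{y_0}$ without a marked point. Each box accounts for at most $2L$ endpoints of arcs in $F_y$, and each arc continues into a box. So for $y\in B$ the set $F_y\cap W_C$ contains at most $nL$ arcs, and by \eqref{eq:components} it has at most $n\Lambda$ components.

Fix a Riemannian metric on $M$. Define $v=0$ on the boxes $U_p$ and $v=s(1-s)$ on each arc, where $s\in[0,1]$ is normalized arclength. This does not depend on the orientation of the arc, and it gives a continuous function $v:g^{-1}(B)\to[0,1]$.

Now take a partition of unity $\{\phi_\alpha\}$ supported in such balls $B_\alpha$, with the corresponding functions $v_\alpha$. We separate the pieces by constants in general position, as in the classical argument of Hurewicz \cite{Hurewicz}. Let $a_\alpha:g^{-1}(B_\alpha)\to\R$ be constant on each piece, with all these constants (for all $\alpha$ and all pieces) algebraically independent over $\Q$. For a small $\eps>0$ put
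$$
u=\sum_\alpha(\phi_\alpha\circ g)\,(a_\alpha+\eps v_\alpha).
$$

Suppose that $k\le n$ indices are active at $y$. Say that two points of $F_y$ are \emph{apart} if they lie in different pieces for every active index. If $x_0,\dots,x_k$ are pairwise apart, then the $k+1$ vectors $(a_\alpha(x_i))_\alpha\in\R^k$ have algebraically independent entries and so are affinely independent. Thus no convex combination of the active $a_\alpha$ takes the same value at all the $x_i$. There are finitely many such configurations of vectors and the set of weights is compact. Hence the largest and the smallest of these values differ by at least some $\eps_0>0$ that does not depend on $y$ or on the points. We take $\eps<\eps_0$.

Then a maximal family of pairwise apart points in a level set of $u|_{F_y}$ has at most $k$ members. Every point of the level set shares a piece with one of them for some active index. So the level set lies in at most $n^2$ pieces and meets at most $n^3\Lambda$ components of $F_y$.

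On a component of $F_y$ we have $u=\mathrm{const}+\eps\bar v$, where $\bar v=\sum\phi_\alpha(y)v_\alpha$. Let $E$ be the set of endpoints of the arcs in this component, taken over all active indices; then $|E|\le2n^2L$. The set $\{\bar v>0\}\setminus E$ is a disjoint union of open intervals with ends in $E$. There are at most $|E|$ intervals, since $F_y$ is a $1$-manifold near $E$. On each of them every active $v_\alpha$ is either zero or strictly concave in arclength, so $\bar v$ is strictly concave. Hence $\bar v$ takes each positive value at most $3|E|\le6n^2L$ times. Its zero set lies in the at most $n$ boxes and $2nL$ endpoints that belong to any one active index, so it is covered by $6n^2L$ boxes. Each of the finitely many components thus has only one exceptional level, and $n^3\Lambda\cdot6n^2L=m$. This proves Claim \ref{claim:continuous}.

\begin{claim}\label{claim:smooth}
There is a smooth function $h$ such that the map $f=(g,h)$ satisfies
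$$
\sum_{x\in f^{-1}(z)}\delta_x(f)\le10\,nm^2L^2\qquad\text{for all }z\in\R^n.
$$
\end{claim}

We approximate $u$ by a function that is a staircase along each fibre of $g$. Boxes are open and $M$ is compact, so there is $\eta>0$ such that every set $F_y\cap\{|u-t|\le3\eta\}$ is covered by $m$ boxes. Let $\chi$ be the smooth function that equals $0$ on $(-\infty,-1]$, equals $1$ on $[1,\infty)$, and has derivative proportional to $\exp(-1/(1-s^2))$ in between. Its second derivative has exactly one zero in $(-1,1)$, and that zero is simple.

Again we first work near one fibre $F_{y_0}$. Choose $\theta$ so that each level of $u|_{F_{y_0}}$ in $\theta+\eta\Z$ has at most $m$ points, none of them in $\Sigma$. Let $T$ be the finite set of all these points. For a small ball $B\ni y_0$ the points $p\in T$ have disjoint neighbourhoods $R_p$, closed in $g^{-1}(B)$, on which $|u-u(p)|<\eta$ and which $f_0$ maps diffeomorphically onto $B\times I_p$, with $I_p$ now a closed interval.

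Rounding $u$ down to $\theta+\eta\Z$ gives a locally constant function on the compact set $F_{y_0}\setminus\bigcup\operatorname{int}R_p$. After shrinking $B$ it extends to a locally constant function $H$ on $g^{-1}(B)\setminus\bigcup\operatorname{int}R_p$ with $|H-u|<\eta$. On each of the two ends of $R_p$ it equals $u(p)$ or $u(p)-\eta$. Extend $H$ across $R_p$ in the form
\begin{equation}\label{eq:step}
\mathrm{const}+\lambda\,\chi\bigl((h_0-c_p)/\sigma\bigr),\qquad[c_p-\sigma,c_p+\sigma]\subset\operatorname{int}I_p.
\end{equation}
Then $H$ is smooth on $g^{-1}(B)$ and $|H-u|<2\eta$. We call $R_p\cap\{|h_0-c_p|<\sigma\}$ the \emph{step} of $p$. The restriction of $H$ to the complement of the steps is locally constant, and at each point of this complement the Taylor series of $H$ is constant.

Take a partition of unity $\{\psi_\alpha\}$ supported in such balls, with the corresponding functions $H_\alpha$. Choose the finitely many numbers $c_p$ to be distinct for all $\alpha$ and $p$, and choose $\sigma$ so small that the intervals in \eqref{eq:step} are pairwise disjoint. Then no two steps meet. Put
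$$
\overline H=\sum_\alpha(\psi_\alpha\circ g)H_\alpha,\qquad h=\overline H+\eps'h_0,
$$
where $\eps'>0$ and $|\eps'h_0|\le\eta$. Note that $|\overline H-u|<2\eta$.

Fix $z=(y,t)$ and consider only the steps of the indices active at $y$. Call the step of $p$ \emph{near} if $|u(p)-t|<4\eta$. There are at most $8nm$ near steps. A near step meets $F_y$ in an arc parametrized by $h_0$, and on this arc $h$ is the sum of $\eps'h_0$ and a function of the form \eqref{eq:step}. Here $\delta_x(f)$ is the order of vanishing of $h-t$ along the arc. If $\lambda\ne0$, then by Rolle's theorem these orders add up to at most $3$; if $\lambda=0$, they add up to at most $1$. So the near steps contribute at most $24nm$ to the sum in Claim \ref{claim:smooth}.

Let $F'$ be $F_y$ with the near steps removed. A point of $F'$ with $|\overline H-t|\le\eta$ satisfies $|u-t|<3\eta$, so it is not in the closure of any remaining step. Hence $\overline H|_{F'}$ is locally constant at such a point. Every point of $f^{-1}(z)$ satisfies $|\overline H-t|\le\eta$. It follows that $f^{-1}(z)$ is covered by $m$ boxes, and that $\overline H$ is constant on each connected subset of $F'$ that meets $f^{-1}(z)$.

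Let $U$ be one of these boxes, lying over $B\times I$. As $U$ is open and closed in $f_0^{-1}(B\times I)$, a near step meets $F_y\cap U$ either in one open arc or not at all. Removing such an arc increases the number of components by at most one. By \eqref{eq:components}, the set $F'\cap U$ has at most $\Lambda+8nm\le9nm$ components. The points of $f^{-1}(z)$ in one component lie in one fibre of $f_0$, so there are at most $L$ of them. At each of them the Taylor series of $\overline H$ is constant modulo the components of $g-y$, and so $\delta_x(f)=\delta_x(f_0)\le L$. The whole sum is therefore at most $9nm^2L^2+24nm\le10nm^2L^2$. This proves Claim \ref{claim:smooth}.

Finally, all maps sufficiently close to $f$ have multiplicity at most $d=10nm^2L^2$. Otherwise there would be maps $f_j\to f$ that are constant on sets of $d+1$ points. Along a subsequence these points would converge to points of one fibre of $f$, and some point $x$ would be the limit of more than $\delta_x(f)$ of them. This contradicts Lemma \ref{lemma:semicont}. Hence
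$$
\mu(M)\le10nm^2L^2\le1440\,n^{15}L^6\le(2n)^{15}L^6,
$$
which proves $a)$.
\end{proof}

\section{Appendix: Algebraic multiplicities of generic maps}

Lemma \ref{lemma:semicont} is a standard fact, and estimates like Lemma \ref{lemma:generic} $a)$ are due to Gabrielov and Khovanskii \cite{GK} and to Pukhlikov \cite{Pukhlikov}. We prove both lemmas in the form used above.

\begin{proof}[Proof of Lemma \ref{lemma:semicont}]
Work in a chart and subtract constants so that $f(x)=0$ and $f_j$ vanishes on its $d$-point set $S_j$. In the space of polynomials of degree less than $d$, those that vanish on $S_j$ form a subspace $V_j$ of codimension $d$. Along a subsequence $V_j$ converges to a subspace $V$ of codimension $d$.

Let $p$ be a polynomial and let $f^i$ be a component of $f$. The Kergin interpolant of $pf_j^i$ at $S_j$ has degree less than $d$ and agrees with $pf_j^i$ on $S_j$, so it lies in $V_j$. Kergin interpolation depends continuously on the nodes and on the function, and it gives the Taylor polynomial when the nodes coincide \cite{Kergin}, \cite{MM}. Hence $V$ contains the Taylor polynomial of order $d-1$ of every $pf^i$, and $\delta_x(f)\ge d$.
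\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:generic}]
The maps of corank at most $\kappa$ form a nonempty open set. We show that each of the three properties holds for a residual subset of it.

For $c)$, the $1$-jets at which $g$ is not a submersion have codimension $2$. Having $n$ such points in one fibre is a condition of codimension $2n+(n-1)^2>n^2$, which multijet transversality excludes.

For $a)$ and $b)$ let $\mathcal O$ be the ring of holomorphic germs at $0\in\C^n$ and $\mathfrak m$ its maximal ideal. An ideal $\mathfrak a$ has codimension greater than $d$ if and only if $\mathfrak a+\mathfrak m^{d+1}$ does. So both properties depend only on jets of order $D=L'+1$, and they define constructible subsets of the space $\mathcal J$ of polynomial maps $(\C^n,0)\to(\C^n,0)$ of degree at most $D$. By Thom's transversality theorem it suffices to show that the jets to be avoided have complex codimension greater than $n$.

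{\it a)} For $S,S'\subset\{1,\dots,n\}$ with $|S|=|S'|$, let $\delta(S,S')$ be the algebraic multiplicity at $0$ of $(f^i)_{i\in S}$ restricted to the coordinate subspace $\C^{S'}$. If $f$ has corank at most $\kappa$, then $\delta(S,S')=1$ for some pair of size $n-\kappa$. Let $|S|=n-j$ and $d=1+\lfloor n/j^2\rfloor$. We show that for each $e\le L$ the jets with
\begin{equation}\label{eq:bad}
\delta(S,S')=e,\qquad\delta(S\cup\{a\},S'\cup\{b\})>de\quad\text{for all }a\notin S,\ b\notin S'
\end{equation}
have codimension at least $j^2d>n$. Outside these sets we can enlarge the pair step by step, for $j=\kappa,\dots,1$, and obtain $\delta_0(f)\le L$.

Fix all the coefficients of $f$ except those of $x_b,\dots,x_b^d$ in $f^a$ for $a\notin S$, $b\notin S'$. For each $b$ the equations $f^i=0$, $i\in S$, then define a fixed complete intersection curve in $\C^{S'\cup\{b\}}$. Let $\gamma$ run over its parametrized branches, with multiplicities $n_\gamma$. We have
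$$
e=\sum n_\gamma\ord(x_b\circ\gamma),\qquad\delta(S\cup\{a\},S'\cup\{b\})=\sum n_\gamma\ord(f^a\circ\gamma).
$$
So \eqref{eq:bad} forces $\ord(f^a\circ\gamma)>d\,\ord(x_b\circ\gamma)$ for some branch $\gamma$. A nonzero polynomial in $x_b$ of degree at most $d$ has order at most $d\,\ord(x_b\circ\gamma)$ on $\gamma$. Hence each branch allows at most one choice of the $d$ free coefficients belonging to $(a,b)$. Thus only finitely many choices of the $j^2d$ free coefficients satisfy \eqref{eq:bad}, which gives the stated codimension.

{\it b)} Let $f\in\mathcal J$ be singular at $0$, with $\delta=\delta_0(f)\le L$. Via $f$ the local ring of the source is a free module of rank $\delta$ over that of the target. Let $\Delta$ be the determinant of multiplication by $J$, so that $\Delta(y)=\prod_{f(x)=y}J(x)$ for general $y$, and let $e$ be the order of $\Delta$ at $0$. By the inequality of arithmetic and geometric means,
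$$
|\Delta(y)|^{-2/\delta}\le\frac1\delta\sum_{f(x)=y}|J(x)|^{-2}.
$$
The right-hand side is integrable near $0$, because the real Jacobian of $f$ is $|J|^2$. Hence $|y|^{-2e/\delta}$ is integrable near $0\in\C^n$, which means that $e<n\delta\le nL$.

Let $\mathcal L$ be the group of $D$-jets of automorphisms of $(\C^n,0)$, represented by polynomial maps $\Psi$. Write $\Psi^{-1}\circ f=(g,h)$ and $\gamma(t)=\Psi(0,t)$. The Jacobian of $(g,h)$ is $J$ times a unit. The ring $\mathcal O/(g)$ is the restriction of the free module above to the curve $\gamma$, so
$$
\dim\mathcal O/(g,J)=\ord(\Delta\circ\gamma).
$$
Choose linear coordinates $(w,z)\in\C^{n-1}\times\C$ on the target in which $\Delta$ is a unit times a Weierstrass polynomial of degree $e$ in $z$, and write $\gamma=(w(t),z(t))$. For fixed $w(t)$ this polynomial has $e$ Puiseux roots $z_i(t)$. If $\ord(\Delta\circ\gamma)>L'>(n+1)e$, then $\ord(z-z_i)>n+1$ for some $i$. This leaves finitely many possibilities for the coefficients of $t,\dots,t^{n+1}$ in $z(t)$. So for each $f$ the elements $\Psi$ with $\dim\mathcal O/(g,J)>L'$ have codimension greater than $n$ in $\mathcal L$.

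Let $\mathcal B$ be the set of jets that violate $b)$ in the $\mathcal L$-invariant open set $\mathcal J_L=\{\delta_0\le L\}$. We have shown that $\{(\Psi,f):\Psi^{-1}\circ f\in\mathcal B\}$ has codimension greater than $n$ in $\mathcal L\times\mathcal J_L$. This set is isomorphic to $\mathcal L\times\mathcal B$, so $\mathcal B$ has codimension greater than $n$ as well.
\end{proof}

\end{document}
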